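\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\let\defn\textbf
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathcal B}
\newcommand{\NN}{\mathcal N}
\newcommand{\GG}{\mathcal G}
\newcommand{\Succ}{\mathcal S}
\newcommand{\VV}{\mathcal V}
\newcommand{\N}{\mathbb N}
\newcommand{\uf}{\mathfrak u}
\newcommand{\cat}{{}^\frown}
\DeclareMathOperator{\Comgr}{Comgr}

\begin{document}

\title{A perfect set theorem for locales\\ and the length of the assembly tower}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Chen constructed a continuous map between quasi-Polish spaces which, as a map of locales, has no $\infty$-Borel image. We determine all locales that are targets of such a map. For a locale $X$, either the third assembly of the frame $\OO(X)$ is Boolean and every map into $X$ has a Borel image, or $X$ contains a Borel copy of $Z\times 2^\N$ with $Z$ nonempty and some continuous map into $X$ has no Borel image. The dichotomy holds for standard $\kappa$-locales and $\kappa$-Borel sets, for every regular $\omega_1\le\kappa\le\infty$.

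It follows that the assembly tower of a frame stops by its third step or never stops, and the bound three is optimal. Thus a frame has a reflection into complete Boolean algebras iff its third assembly is Boolean. We also answer a question of Chen by showing that Borel surjectivity, and hence inclusion between analytic sets, does not depend on $\kappa$.
\end{abstract}

\section{Introduction}

This paper concerns two questions about a locale $X$: whether its Borel hierarchy terminates, and whether its analytic sets are all Borel. For a Polish space, the perfect set theorem answers the classical forms of both. A countable space has only $F_\sigma$ subsets. An uncountable one contains Cantor space, and therefore has Borel sets of every countable rank as well as non-Borel analytic sets; see \cite{K}.

The \defn{assembly} $\NN(L)$ of a frame $L$, introduced by Isbell \cite{I}, is obtained by freely complementing the elements of $L$. Iterating, with colimits at limit stages, gives the \defn{assembly tower}
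\[
L\subseteq\NN(L)\subseteq\NN^2(L)\subseteq\dotsb\subseteq\NN^\alpha(L)\subseteq\dotsb.
\]
The tower stops as soon as it reaches a Boolean algebra, and it does so iff $L$ has a reflection into the category of complete Boolean algebras. Deciding when this happens is the \defn{reflection problem}; see \cite{W}.

Chen \cite{C} treats the tower over $L=\OO(X)$ as the Borel hierarchy of $X$. Its union $\BB_\infty(X)$, which may be a proper class, is the algebra of \defn{$\infty$-Borel sets}. He develops a parallel theory of $\kappa$-Borel sets $\BB_\kappa(X)$ and $\kappa$-analytic sets $\kappa\Sigma^1_1(X)$ for \defn{standard $\kappa$-locales}, those whose frames have presentations of size $<\kappa$. Every locale is standard for $\kappa=\infty$, and $\kappa=\omega_1$ gives the quasi-Polish spaces. Chen proves that there is a continuous map into a countable power of Sierpi\'nski space with no $\kappa$-Borel image for any $\omega_1\le\kappa\le\infty$.

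\subsection{Overview of results}

Our main result replaces the particular target in Chen's theorem by a necessary and sufficient condition.

\begin{theorem}[perfect set theorem]\label{thm:main}
Let $\omega_1\le\kappa\le\infty$ be regular and let $X$ be a standard $\kappa$-locale. The following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\NN^3(\OO(X))$ is not Boolean;
\item $\BB_\infty(X)$ is a proper class;
\item some $\kappa$-Borel set in $X$ is $\kappa$-Borel isomorphic to $Z\times2^\N$, for a nonempty standard $\kappa$-Borel locale $Z$;
\item there is a $\kappa$-Borel surjection $X\to2^\N$;
\item some continuous map from a standard $\kappa$-locale to $X$ has no $\mu$-Borel image for any regular $\kappa\le\mu\le\infty$;
\item $\BB_\kappa(X)\subsetneq\kappa\Sigma^1_1(X)$.
\end{enumerate}
\end{theorem}

The factor $Z$ is needed because $X$ may have no points. When $\kappa=\omega_1$, the locale $Z$ has a point, and (iii) says that $X$ is uncountable. When $\kappa=\infty$, the theorem has the following algebraic content, which solves the reflection problem.

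\begin{theorem}[length of the assembly tower]\label{thm:tower}
For every frame $L$, exactly one of the following holds:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\NN^3(L)$ is Boolean;
\item the free complete Boolean algebra on countably many generators embeds completely into $\bigcup_\alpha\NN^\alpha(L)$, so that no $\NN^\alpha(L)$ is Boolean.
\end{enumerate}
The ordinals that occur as the least $\alpha$ with $\NN^\alpha(L)$ Boolean are exactly $0,1,2,3$.
\end{theorem}

So the theorem of Gaifman \cite{G} and Hales \cite{H}, that this free algebra is a proper class, is the only obstruction to a Boolean reflection.

Our last result answers the question in \cite[\S1.1 and \S4.1]{C} of whether $\infty$-analytic sets extend the classical analytic sets. It is also what makes condition (iv) above unambiguous.

\begin{theorem}[absoluteness]\label{thm:abs}
Let $\omega_1\le\kappa\le\mu\le\infty$ be regular. A $\kappa$-Borel map between standard $\kappa$-Borel locales is $\kappa$-Borel surjective iff it is $\mu$-Borel surjective. Hence there is a canonical order-embedding $\kappa\Sigma^1_1(X)\to\mu\Sigma^1_1(X)$ for every standard $\kappa$-Borel locale $X$.
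\end{theorem}

\subsection{Earlier work and methods}

Frames with a Boolean first assembly were characterized by Beazer and Macnab \cite{BM}, and in the spatial case by Simmons \cite{Sim}. The higher assemblies and the reflection problem were studied by Wilson \cite{W} and Plewe \cite{P}; see also \cite{MM}. We know of no earlier bound, finite or transfinite, on the stage at which a tower can stop. We include an example stopping at stage three so that optimality is proved here, but claim no priority for the existence of such examples. The bound depends on the algebra being generated \emph{freely}: a countably generated complete Boolean algebra can need any number $\le\omega_1$ of steps to be generated \cite[Theorem~8.2]{M}.

The main step is a resolvability argument. If the tower has not stopped at stage three, we find a class of sublocales each of which contains two disjoint dense unions of smaller sublocales from the class. One can then build a generic point of $X$ while recording an arbitrary sequence of binary choices. This construction is modeled on the strong Choquet game \cite[\S8]{K} and on Solovay's proof \cite{Sol} of the Gaifman--Hales theorem by collapsing cardinals. It can be read as building a point in a forcing extension, in the sense of Bannister \cite{B}, although no forcing is needed to state or check it. We pass from $\infty$ to $\kappa$ by L\'evy's absoluteness theorem \cite{L}.

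\subsection{Structure of paper}

Section~\ref{sec:prelim} lists the known results that we use. Section~\ref{sec:tower} proves Theorem~\ref{thm:tower}, using only Section~\ref{sec:prelim-loc}. Section~\ref{sec:analytic} proves Theorems~\ref{thm:abs} and~\ref{thm:main}. We work in ZFC.

\section{Locales and Borel sets}\label{sec:prelim}

In this section, we fix notation and state the background results. All of them can be found in \cite{C}, to which the section numbers in parentheses refer.

\subsection{The Borel hierarchy}\label{sec:prelim-loc}

For a locale $X$, the algebra $\BB_\infty(X)$ has all set-indexed joins and meets, and is freely generated by the frame $\OO(X)$. We write its operations as $\bigcup,\bigcap,\neg$, and \textbf{all such operations are taken in $\BB_\infty(X)$}. Two Borel sets \defn{meet} if their intersection is not $\emptyset$. An \defn{$\infty$-Borel map} $f:X\to Y$ is a complete homomorphism $f^*:\BB_\infty(Y)\to\BB_\infty(X)$. Every continuous map induces one.

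Put $\Sigma^0_{n+1}(X):=\NN^n(\OO(X))$, and let $\Pi^0_{n+1}(X)$ consist of the complements of these sets. In particular, $\NN^3(\OO(X))$ is Boolean iff $\BB_\infty(X)=\Sigma^0_4(X)$. A \defn{locally closed} set is the intersection of an open set and a closed set.

\begin{enumerate}[label=(L\arabic*)]
\item\label{L:hier} Each $\Sigma^0_n(X)$ is closed under finite intersections and arbitrary unions, and $\Sigma^0_{n+1}(X)$ consists of the unions of differences of $\Sigma^0_n$ sets. The \defn{dissolution} $X_d$, defined by $\OO(X_d)=\Sigma^0_2(X)$, has the same Borel sets as $X$, and $\Sigma^0_n(X_d)=\Sigma^0_{n+1}(X)$ (\S2.8, \S3.3).

\item\label{L:sub} (Isbell) The sublocales of $X$ are the $\Pi^0_2$ sets, that is, the intersections of sets $\neg A\cup B$ with $A,B$ open. Equivalently, they are the closed sets of $X_d$. The open sets and the Borel sets of a sublocale are the traces of those of $X$ (\S3.4).

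\item\label{L:baire} (Isbell) The complement $\Comgr(X)$ of the union of all closed nowhere dense sets is the smallest dense sublocale of $X$. Every Borel subset of $\Comgr(X)$ is relatively open in it (\S3.8).

\item\label{L:GH} (Gaifman--Hales) $\BB_\infty(2^\N)$ is the free complete Boolean algebra on the sets $[r(n)=1]$, $n\in\N$, and is a proper class (\S2.1, \S3.5).

\item\label{L:prod} If $Z\ne\emptyset$, then $\pi^*:\BB_\infty(Y)\to\BB_\infty(Z\times Y)$ is injective, where $\pi$ is the projection (\S2.8).
\end{enumerate}

\subsection{Standard Borel locales}

Let $\omega_1\le\kappa\le\infty$ be regular. A \defn{standard $\kappa$-Borel locale} $X$ is the formal dual of a $\kappa$-complete Boolean algebra $\BB_\kappa(X)$ with a presentation of size $<\kappa$. For regular $\mu\ge\kappa$, the same presentation makes $X$ a standard $\mu$-Borel locale, with $\BB_\kappa(X)\subseteq\BB_\mu(X)$, and this passage preserves $\kappa$-ary limits. Standard $\kappa$-locales, and $\kappa$-Borel sets in standard $\kappa$-Borel locales, are standard $\kappa$-Borel locales.

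A $\kappa$-Borel map $f:W\to X$ is \defn{$\mu$-Borel surjective} if $f^*$ is injective on $\BB_\mu(X)$. Its \defn{$\mu$-Borel image}, if there is one, is the least $C\in\BB_\mu(X)$ with $f^*(C)=W$. Equivalently, $f$ factors through $C$ by a $\mu$-Borel surjective map.

The \defn{$\kappa$-analytic sets} in $X$ are represented by $\kappa$-Borel maps $W\to X$ with $W$ standard. The set represented by $f$ is contained in the set represented by $f'$ iff the pullback of $f'$ along $f$ is $\kappa$-Borel surjective. It is $\kappa$-Borel iff $f$ has a $\kappa$-Borel image (\S4.1).

In the following statements, all Borel locales are standard $\kappa$-Borel and all maps are $\kappa$-Borel.

\begin{enumerate}[label=(B\arabic*)]
\item\label{B:mono} (LaGrange) A monomorphism is an isomorphism onto a $\kappa$-Borel set (\S3.4).

\item\label{B:sep} (LaGrange) If $a:A\to Y$ and $a':A'\to Y$ have empty fiber product, there is $B\in\BB_\kappa(Y)$ with $a^*(B)=A$ and $a'^*(B)=\emptyset$ (\S4.2).

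\item\label{B:top} If $X$ is a standard $\kappa$-locale and $f:W\to X$, then $W$ underlies a standard $\kappa$-locale on which $f$ is continuous (\S3.3).

\item\label{B:rep} For $f:W\to X$, one can write $W=\varprojlim_{i\in I}W_i$ over $X$, where $I$ is directed, $|I|<\kappa$, and each $W_i$ is a union of $<\kappa$ many $\kappa$-Borel sets on which the map $W_i\to X$ is a monomorphism (\S4.3).

\item\label{B:lim} If all transition maps of a codirected diagram of size $<\kappa$ are $\kappa$-Borel surjective, so are the projections from its limit (\S3.4).

\item\label{B:chen} (Chen) There is a Borel map $p:M\to2^\N$ of standard Borel spaces with no $\mu$-Borel image for any regular $\omega_1\le\mu\le\infty$ (\S4.4, composed with a Borel isomorphism of the target with $2^\N$).
\end{enumerate}

\section{The assembly tower}\label{sec:tower}

In this section, we prove Theorem~\ref{thm:tower}. Throughout, $X$ is an arbitrary locale and ``Borel'' means ``$\infty$-Borel''. The following configuration takes the place of a Cantor scheme.

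\begin{definition}
A \defn{resolving family} in $X$ is a nonempty set $\GG$ of nonempty sublocales, together with, for each $G\in\GG$, a partitioned family $\Succ(G)=\Succ_0(G)\sqcup\Succ_1(G)\subseteq\GG$ such that:
\begin{itemize}
\item the members of $\Succ(G)$ are pairwise disjoint and contained in $G$;
\item every open set meeting $G$ meets both a member of $\Succ_0(G)$ and a member of $\Succ_1(G)$.
\end{itemize}
\end{definition}

\subsection{Finding a resolving family}

A \defn{cell} of a sublocale $G$ is a nonempty intersection of $G$ with a locally closed set. Cells are sublocales, and the cells of a cell $E$ of $G$ are exactly the cells of $G$ contained in $E$. A sublocale $H\subseteq G$ is \defn{thin in $G$} if it contains no cell of $G$. Put
\[
G^\flat:=G\setminus\bigcup\{H\mid H\text{ is thin in }G\}.
\]

Regard $G$ as a closed sublocale of $X_d$. Its cells then form a base, and its thin sublocales are its closed nowhere dense sets. Thus $G^\flat$ is its smallest dense sublocale. By \ref{L:hier}--\ref{L:baire}, $G^\flat\in\Pi^0_3(X)$, it is nonempty when $G$ is, and each of its Borel subsets has the form $G^\flat\cap A$ with $A\in\Sigma^0_2(X)$.

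\begin{lemma}\label{lem:cover}
If $X=\bigcup_G G^\flat$, where $G$ ranges over all sublocales, then $\BB_\infty(X)=\Sigma^0_4(X)$.
\end{lemma}
\begin{proof}
A Borel set $B$ is the union of the sets $B\cap G^\flat$. Each is the intersection of a $\Pi^0_3$ set and a $\Sigma^0_2$ set, hence is $\Sigma^0_4$.
\end{proof}

\begin{proposition}\label{prop:resolve}
If $R:=X\setminus\bigcup_G G^\flat$ is nonempty, then $X$ has a resolving family.
\end{proposition}
\begin{proof}
Let $\GG$ be the set of nonempty sublocales all of whose cells meet $R$. Every cell of a member of $\GG$ is in $\GG$.

Every sublocale $H$ meeting $R$ contains a member of $\GG$. Indeed, remove from $H$ all its cells that are disjoint from $R$. What remains is a sublocale $H'\supseteq H\cap R$. If $E$ is locally closed and $H'\cap E\cap R=\emptyset$, then $H\cap E\cap R=\emptyset$, so $H\cap E$ was removed and $H'\cap E=\emptyset$. Thus $H'\in\GG$. In particular, $\GG\ne\emptyset$.

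Fix $G\in\GG$. A \defn{marked cell} is a pair $(E,H)$, where $E$ is a cell of $G$, $H\in\GG$ is thin in $G$, and $H\subseteq E\subseteq\overline H$. Here $\overline H$ is the closure in $X$. For such a pair, every open set meeting $E$ meets $H$.

We claim that for every cell $E_0$ of $G$ there is a marked cell $(E,H)$ with $E\subseteq E_0$. The set $E_0\cap R$ is nonempty and disjoint from $E_0^\flat$. So $R$ meets some sublocale thin in $E_0$, and this sublocale contains some $H\in\GG$. Then $H$ is thin in $E_0$, hence in $G$. Take $E:=E_0\cap\overline H$.

Choose a maximal family $(E_j,H_j)_j$ of marked cells with the $E_j$ pairwise disjoint. Next choose a maximal family $(E'_k,H'_k)_k$ of marked cells such that the $E'_k$ are pairwise disjoint and each lies in some $E_j\setminus H_j$. Put
\[
\Succ_0(G):=\{H_j\}_j,\qquad \Succ_1(G):=\{H'_k\}_k.
\]
All of these sublocales are pairwise disjoint, by construction.

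Let $U$ be an open set meeting $G$. By the claim and the first maximality, the cell $U\cap G$ meets some $E_j$. Hence $U$ meets $H_j$. Since $H_j$ is thin, the cell $U\cap E_j$ is not contained in $H_j$. Now $\neg H_j$ is a union of locally closed sets, so $(U\cap E_j)\setminus H_j$ contains a cell of $G$. By the claim and the second maximality, this cell meets some $E'_k$. Hence $U$ meets $H'_k$.
\end{proof}

\subsection{Coding a real}

For an infinite cardinal $\lambda$, let $\lambda^\N$ be the localic power of the discrete locale $\lambda$, and put
\[
Z_\lambda:=\bigcap_{\xi<\lambda}\ \bigcap_{m\in\N}\ \bigcup_{n\ge m}[z(n)=\xi]\ \subseteq\ \lambda^\N.
\]
This is the locale of sequences taking every value infinitely often. It is an intersection of dense open sets, so it is nonempty by \ref{L:baire}.

\begin{proposition}\label{prop:code}
If $X$ has a resolving family, then there are an infinite cardinal $\lambda$, a continuous map $h:Z_\lambda\times2^\N\to X$, and a Borel map $g:X\to2^\N$ such that $g\circ h$ is the projection.
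\end{proposition}
\begin{proof}
List all subsets of $\OO(X)$ as $(\VV_\xi)_{\xi<\lambda}$, with $\lambda$ infinite and repetitions allowed. For each $t\in(\lambda\times2)^{<\N}$, we choose $G_t\in\GG$ and an open set $U_t$ meeting $G_t$. Start with any $G_\emptyset\in\GG$ and $U_\emptyset:=X$. Given $G_t,U_t$, and $t'=t\cat(\xi,i)$, proceed as follows:
\begin{itemize}
\item If some $V\in\VV_\xi$ meets $U_t\cap G_t$, choose one and put $U_{t'}:=U_t\cap V$. Otherwise put $U_{t'}:=U_t$.
\item In either case $U_{t'}$ meets $G_t$. Choose $G_{t'}\in\Succ_i(G_t)$ meeting $U_{t'}$.
\end{itemize}
Both $U_t$ and $G_t$ decrease as $t$ is extended.

Regard $Z_\lambda\times2^\N$ as a sublocale of $(\lambda\times2)^\N$, and let $[t]$ be its clopen cylinder determined by $t$. The cylinders of any fixed length partition it. For $A\in\OO(X)$, define
\[
h^*(A):=\bigcup\{[t]\mid U_t\subseteq A\}.
\]
This map is monotone and preserves the top element. It preserves binary intersections, because cylinders that meet have comparable indices. We claim that, for every $s$, every open $A$, and every $\VV\subseteq\OO(X)$,
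\begin{equation}\label{eq:key}
A\cap G_s\subseteq\bigcup\VV
\quad\Longrightarrow\quad
[s]\cap h^*(A)\subseteq\bigcup_{V\in\VV}h^*(V).
\end{equation}

Let $\VV=\VV_\xi$. The set $[s]\cap h^*(A)$ is a union of cylinders $[t]$ with $t\supseteq s$ and $U_t\subseteq A$. By the definition of $Z_\lambda$, each such $[t]$ is the union of the cylinders $[u\cat(\xi,i)]$ with $u\supseteq t$ and $i<2$. For such $u$,
\[
\emptyset\ne U_u\cap G_u\subseteq A\cap G_s\subseteq\bigcup\VV_\xi.
\]
So some member of $\VV_\xi$ meets $U_u\cap G_u$. The construction therefore gives $U_{u\cat(\xi,i)}\subseteq V$ for some $V\in\VV_\xi$, and $[u\cat(\xi,i)]\subseteq h^*(V)$. This proves \eqref{eq:key}.

Taking $s=\emptyset$ and $A=\bigcup\VV$ in \eqref{eq:key} shows that $h^*$ preserves unions. Thus it defines a continuous map $h$, and extends to Borel sets. Write $G_s=\bigcap_j(\neg A_j\cup B_j)$ with $A_j,B_j$ open. Applying \eqref{eq:key} to $A_j\cap G_s\subseteq B_j$ for each $j$ gives
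\begin{equation}\label{eq:inG}
[s]\subseteq h^*(G_s).
\end{equation}

It remains to decode the binary coordinates. Call $(G^0,\dots,G^n)$ a \emph{path} if $G^0=G_\emptyset$ and $G^{k+1}\in\Succ(G^k)$ for $k<n$. Distinct paths of the same length have disjoint last terms, as one sees at the first place where they differ. Let $D_{n,i}$ be the union of the last terms of the paths $(G^0,\dots,G^{n+1})$ with $G^{n+1}\in\Succ_i(G^n)$. Then $D_{n,0}\cap D_{n,1}=\emptyset$.

If $t$ has length $n+1$ and last entry $(\xi,i)$, then $G_t\subseteq D_{n,i}$. By \eqref{eq:inG}, it follows that $Z_\lambda\times[r(n)=i]\subseteq h^*(D_{n,i})$ for $i=0,1$. By disjointness, these inclusions are equalities. Using \ref{L:GH}, define $g$ by $g^*([r(n)=1]):=D_{n,1}$. Then $g\circ h$ is the projection.
\end{proof}

The map $h$ need not be injective, since $h(z,r)$ may forget $z$. We can correct this by coding $z$ into $r$.

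\begin{proposition}\label{prop:embed}
If $X$ has a resolving family, then for some $\lambda$ there is a continuous map $k:Z_\lambda\times2^\N\to X$ such that $k^*$ is surjective on Borel sets.
\end{proposition}
\begin{proof}
Take $\lambda,h,g$ as above. Let $e:Z_\lambda\to2^{\N\times\N}$ be the continuous map whose $(m,n)$th coordinate is the indicator of $[z(m)<z(n)]$. As in \cite{Sol}, in $Z_\lambda$ we have
\[
[z(n)\le\xi]=\bigcap_m\Bigl(\neg[z(m)<z(n)]\ \cup\ \bigcup_{\eta<\xi}[z(m)\le\eta]\Bigr).
\]
To check this, restrict to each $[z(n)=\zeta]$; when $\zeta>\xi$, use that the sets $[z(m)=\xi]$ cover $Z_\lambda$. By induction on $\xi$, all the sets $[z(n)\le\xi]$ lie in the image of $e^*$. These generate $\BB_\infty(Z_\lambda)$, so $e^*$ is surjective.

Let $j:Z_\lambda\times2^\N\to2^\N$ be $e\times1$ followed by a homeomorphism $2^{\N\times\N}\times2^\N\cong2^\N$. Then $j^*$ is surjective. Put $k(z,r):=h(z,j(z,r))$. Since $g\circ k=j$, the map $k^*$ is surjective too.
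\end{proof}

\subsection{A tower of length three}

Fix a nonprincipal ultrafilter $\uf$ on $\N$. Call $T\subseteq\N^{<\N}$ open if it is closed under initial segments and $\{n\mid s\cat n\in T\}\in\uf$ for each $s\in T$. This defines a topology. In this subsection, $X$ denotes its locale, and we call the elements of $\N^{<\N}$ \emph{nodes}.

Inclusions between finite Boolean combinations of open sets, and covers of closed sets by open sets, reduce to inequalities in $\OO(X)$. They may therefore be checked on nodes. All other unions are still taken in $\BB_\infty(X)$.

\begin{proposition}\label{prop:three}
$\NN^3(\OO(X))$ is Boolean, but $\NN^2(\OO(X))$ is not.
\end{proposition}
\begin{proof}
Let $F_s$ be the closed set whose nodes are the extensions of $s$. Put
\[
P_s:=F_s\setminus\bigcup_nF_{s\cat n},\qquad P:=\bigcup_sP_s.
\]
By induction on $n$,
\begin{equation}\label{eq:level}
X=P\cup\bigcup_{|s|=n}F_s.
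\end{equation}

The nodes of a closed set $C$ are closed under extension. For each minimal node $t$ of $C$, the set $\neg C\cup F_t$ is open. These open sets cover $C$, so $C$ is the union of its relatively open subsets $F_t$, for $t$ minimal in $C$.

Every nonempty relatively open subset of $F_s$ contains the node $s$ and is dense. So the closed nowhere dense subsets of $F_s$ are its proper closed subsets. By the preceding paragraph, their union is $\bigcup_nF_{s\cat n}$. Hence $P_s=\Comgr(F_s)$. Its only open sets are $\emptyset$ and itself, so it is an atom of $\BB_\infty(X)$, and $P_s^\flat=P_s$.

\emph{The second assembly is not Boolean.} Let $G$ be a nonempty sublocale and $t$ a minimal node of $\overline G$. Then $G\cap F_t$ is dense in $F_t$, so $P_t\subseteq G$. Thus every nonempty sublocale meets $P$.

On the other hand, every cell of $X$ contains some node together with $\uf$-many of its immediate successors. A cell contained in $P_s$ could contain no node other than $s$. So each $P_s$ is thin in $X$, and $X^\flat\cap P=\emptyset$. The nonempty set $X^\flat$ therefore contains no nonempty sublocale. By \ref{L:hier}, every $\Sigma^0_3$ set is a union of sublocales. Hence $X^\flat\notin\Sigma^0_3(X)$.

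\emph{The third assembly is Boolean.} By Lemma~\ref{lem:cover}, it is enough to show $X=X^\flat\cup P$. So let $H$ be thin in $X$; we must show $H\subseteq P$. The argument is a version of the usual rank analysis of Laver forcing with an ultrafilter. Put $D:=\neg H$. This is a union of locally closed sets, and it meets every cell of $X$. Call a node $s$ \emph{good} if there is an open $T\ni s$ with $T\cap F_s\subseteq D\cup P$.

Suppose that $s\cat n$ is good, witnessed by $T_n$, for all $n$ in some $A\in\uf$. Let $T$ consist of $s$, the nodes outside $F_s$, and the nodes of $T_n\cap F_{s\cat n}$ for $n\in A$. Then $T$ is open. Since $F_s=P_s\cup\bigcup_nF_{s\cat n}$, it witnesses that $s$ is good. Consequently, a node that is not good has $\uf$-many immediate successors that are not good.

Suppose $s$ is not good. Let $T$ consist of the nodes outside $F_s$ and the nodes $t\supseteq s$ such that no $u$ with $s\subseteq u\subseteq t$ is good. Then $T$ is open, and $T\cap F_s$ is a cell. It therefore meets some $U\cap C\subseteq D$, with $U$ open and $C$ closed. Choose a node $t$ in $T\cap F_s\cap U\cap C$. Then $U\cap F_t\subseteq U\cap C\subseteq D$, so $t$ is good, contrary to $t\in T\cap F_s$.

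Thus every node $s$ is good, witnessed by some $T_s$. Let $O_n$ consist of the nodes of length $<n$ and the nodes of $T_s\cap F_s$ for $|s|=n$. The sets $O_n$ are open and cover $X$. For $|s|=n$ we have $O_n\cap F_s=T_s\cap F_s$, so \eqref{eq:level} gives $O_n\subseteq D\cup P$. Hence $X=D\cup P$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tower}]
Write $L=\OO(Y)$. If $\NN^3(L)$ is not Boolean, then $Y$ has a resolving family, by Lemma~\ref{lem:cover} and Proposition~\ref{prop:resolve}. Take $g,h$ from Proposition~\ref{prop:code}. By \ref{L:prod}, $h^*\circ g^*$ is injective, so $g^*:\BB_\infty(2^\N)\to\BB_\infty(Y)$ is a complete embedding. By \ref{L:GH}, this gives (b), and (b) excludes (a).

If $L$ is the frame of Proposition~\ref{prop:three}, then the towers of $L,\NN(L),\NN^2(L),\NN^3(L)$ stop at stages $3,2,1,0$, respectively.
\end{proof}

\section{Analytic sets}\label{sec:analytic}

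In this section, we transfer the preceding results to standard $\kappa$-locales and determine when Borel images exist. Fix a regular $\omega_1\le\kappa\le\infty$.

\subsection{Absoluteness}

By a \defn{$\kappa$-system} we mean a list of $<\kappa$ many inclusions and non-inclusions between Borel sets, and equations between Borel maps. These may involve given standard $\kappa$-Borel locales, $\kappa$-Borel sets and $\kappa$-Borel maps, as well as $<\kappa$ many unknown Borel locales, sets and maps. The expressions are formed by finite Boolean operations, finite products, composition and preimage. A Borel set may serve as the domain or codomain of a map.

\begin{lemma}[reflection]\label{lem:reflect}
If a $\kappa$-system has an $\infty$-Borel solution, then it has a solution consisting of standard $\kappa$-Borel locales, $\kappa$-Borel sets and $\kappa$-Borel maps.
\end{lemma}
\begin{proof}
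Assume $\kappa<\infty$. A \emph{term} over an ordinal $\lambda$ is built from $x_\xi,\neg x_\xi$ ($\xi<\lambda$) by set-indexed $\bigwedge$ and $\bigvee$. It denotes an element of the free complete Boolean algebra on $\lambda$.

Combining the relations of a presentation into one term codes a Borel locale by a pair $(\lambda,\varphi)$. Its Borel sets are coded by terms, modulo $\varphi$. A map $(\lambda,\varphi)\to(\lambda',\varphi')$ is coded by terms $(\psi_\xi)_{\xi<\lambda'}$ over $\lambda$ such that $\varphi\le\varphi'[\psi]$. The operations allowed in a system are computed on codes by renaming, substitution and Boolean combination. These are $\Delta_1$ operations in the L\'evy hierarchy. Since $\kappa$ is regular, the standard $\kappa$-Borel locales, and the $\kappa$-Borel sets and maps between them, are those with codes in $H_\kappa$, the sets of hereditary size $<\kappa$. Every condition in a system reduces to assertions $\varphi=\top$ and $\varphi\ne\top$ about terms.

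Both kinds of assertion are $\Sigma_1$. By the cut-free completeness theorem \cite[\S2.10]{C}, $\varphi=\top$ iff $\{\varphi\}$ is derivable by the following rules for finite sets $\Gamma$ of terms:
\begin{itemize}
\item $\Gamma$ is derivable if it contains some $x_\xi$ and $\neg x_\xi$;
\item $\Gamma$ is derivable if $\bigwedge A\in\Gamma$ and $\Gamma\cup\{a\}$ is derivable for all $a\in A$;
\item $\Gamma$ is derivable if $\bigvee A\in\Gamma$ and $\Gamma\cup\{a\}$ is derivable for some $a\in A$.
\end{itemize}
Only finite sets of subterms of $\varphi$ are relevant. A witness to $\varphi=\top$ is an ordinal-ranked family of such sets, containing $\{\varphi\}$, in which each member follows by a rule from members of smaller rank. A witness to $\varphi\ne\top$ is a family of such sets that is closed under the rules and omits $\{\varphi\}$.

Solvability of the system is therefore a $\Sigma_1$ statement with a parameter in $H_\kappa$. L\'evy's theorem \cite{L} says that $H_\kappa$ is a $\Sigma_1$-elementary substructure of the universe for every uncountable $\kappa$. So there is a solution coded in $H_\kappa$.
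\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abs}]
Let $f:W\to X$ be the map. Since $\BB_\kappa(X)\subseteq\BB_\mu(X)\subseteq\BB_\infty(X)$, it suffices to show that $\kappa$-Borel surjectivity implies $\infty$-Borel surjectivity. If the latter fails, the system
\[
C\ne\emptyset,\qquad f^*(C)=\emptyset
\]
has an $\infty$-Borel solution $C\subseteq X$. By Lemma~\ref{lem:reflect}, it has a $\kappa$-Borel solution, so the former fails too.

Inclusion between analytic sets is defined by surjectivity of a pullback. It is therefore preserved and reflected when we pass from $\kappa$ to $\mu$.
\end{proof}

As explained in \cite[\S4.1]{C}, Theorem~\ref{thm:abs} also gives canonical forgetful functors from analytic $\kappa$-Borel locales to analytic $\mu$-Borel locales.

\subsection{Existence of images}

If $\BB_\infty(X)$ is a set, then $\infty$-Borel images in $X$ exist by taking intersections. We need the stronger fact that they are $\kappa$-Borel.

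\begin{proposition}\label{prop:small}
Let $f:W\to X$ be a $\kappa$-Borel map between standard $\kappa$-Borel locales. If $\BB_\infty(X)$ is a set, then $f$ has a $\kappa$-Borel image.
\end{proposition}
\begin{proof}
Write $W=\varprojlim_iW_i$ as in \ref{B:rep}, with projections $\pi_i:W\to W_i$, transition maps $f_{ij}:W_i\to W_j$ for $i\ge j$, and maps $q_i:W_i\to X$. By \ref{B:mono}, each $W_i$ is covered by Borel sets isomorphic to Borel subsets of $X$. So $\BB_\infty(W_i)$ is a set. Hence $f$ and the $\pi_i$ have $\infty$-Borel images $C\subseteq X$ and $C_i\subseteq W_i$. They satisfy
\begin{equation}\label{eq:sys1}
f^*(C)=W,\quad \pi_i^*(C_i)=W,\quad C_i\subseteq f_{ij}^*(C_j),\quad C_i\subseteq q_i^*(C).
\end{equation}

The restrictions $f_{ij}:C_i\to C_j$ and $q_i:C_i\to C$ are $\infty$-Borel surjective, because their composites with $\pi_i$ are. Each of them is a monomorphism on every member of a Borel cover of $C_i$; for $f_{ij}$, this follows from $q_i=q_j\circ f_{ij}$. By \ref{B:mono}, it maps each member isomorphically onto a Borel set, and by surjectivity these sets cover the target. Disjointifying them and combining the inverse maps gives a section. Thus there are $\infty$-Borel maps $s_{ij}:C_j\to C_i$ and $s_i:C\to C_i$ with
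\begin{equation}\label{eq:sys2}
f_{ij}\circ s_{ij}=1_{C_j},\qquad q_i\circ s_i=1_C.
\end{equation}

Conditions \eqref{eq:sys1} and \eqref{eq:sys2} form a $\kappa$-system in the unknowns $C,C_i,s_{ij},s_i$. By Lemma~\ref{lem:reflect}, we may replace our solution by a $\kappa$-Borel one. For this solution, \eqref{eq:sys1} gives $W=\varprojlim_iC_i$, and \eqref{eq:sys2} shows that the maps $C_i\to C_j$ and $C_i\to C$ are $\kappa$-Borel surjective. By \ref{B:lim}, so is $W\to C_i\to C$. Hence $C$ is the $\kappa$-Borel image of $f$.
\end{proof}

\subsection{The dichotomy}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i)$\Rightarrow$(iii). By Lemma~\ref{lem:cover} and Propositions~\ref{prop:resolve} and~\ref{prop:embed}, there is an $\infty$-Borel monomorphism $Z_\lambda\times2^\N\to X$. By \ref{B:mono}, there are thus a nonempty Borel locale $Z$, a Borel set $K\subseteq X$, and mutually inverse Borel maps between $K$ and $Z\times2^\N$. This is a solution of a $\kappa$-system, so Lemma~\ref{lem:reflect} gives (iii).

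(iii)$\Rightarrow$(iv). Map $K\cong Z\times2^\N$ to $2^\N$ by the projection, and map $\neg K$ to a point. The resulting map is $\kappa$-Borel surjective by \ref{L:prod}.

(iv)$\Rightarrow$(ii). By Theorem~\ref{thm:abs}, the surjection induces an embedding $\BB_\infty(2^\N)\to\BB_\infty(X)$. Apply \ref{L:GH}.

(ii)$\Rightarrow$(i). If $\NN^3(\OO(X))$ is Boolean, then it equals $\BB_\infty(X)$, which is therefore a set.

(iii)$\Rightarrow$(v). Identify $K\subseteq X$ with $Z\times2^\N$, let $p:M\to2^\N$ be as in \ref{B:chen}, and put
\[
f:=1_Z\times p:Z\times M\to K\subseteq X.
\]
By \ref{B:top}, we can make $Z\times M$ a standard $\kappa$-locale on which $f$ is continuous.

Suppose $f$ has a $\mu$-Borel image $C$, where $\mu\ge\kappa$. Then $C\subseteq K$. The fiber product of $p$ with the projection $K\setminus C\to2^\N$ is $f^*(K\setminus C)=\emptyset$. By \ref{B:sep}, applied with $\mu$ in place of $\kappa$, there is $B\in\BB_\mu(2^\N)$ with $p^*(B)=M$ and $Z\times B\subseteq C$. If $B'\in\BB_\mu(2^\N)$ also satisfies $p^*(B')=M$, then $f$ lands in $Z\times B'$, so
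\[
Z\times B\subseteq C\subseteq Z\times B'.
\]
By \ref{L:prod}, $B\subseteq B'$. Thus $B$ is a $\mu$-Borel image of $p$, contradicting \ref{B:chen}.

(v)$\Rightarrow$(vi). Take $\mu=\kappa$.

(vi)$\Rightarrow$(ii). This is the contrapositive of Proposition~\ref{prop:small}.
\end{proof}

\end{document}
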